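# A necessary and sufficient condition for mixing of infinite measure Young towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an aperiodic Young tower, invertible or not, is mixing in the sense of Krickeberg if and only if a return to the base at a late time is unlikely to be a first return. No assumption is made on the tails of the return time, and mixing implies mixing of all orders. For recurrent Markov chains this characterises the strong ratio limit property. We deduce that every $C^2$ intermittent interval map with finitely many full increasing branches is mixing, whatever its behaviour at the neutral fixed points. We also show that every aperiodic tower is rationally weakly mixing, which answers two questions of Aaronson. For regularly varying tails, we prove the dynamical Caravenna–Doney theorem and obtain mixing rates for invertible systems without exponential contraction or a smooth stable foliation.

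## 1. Introduction

### 1.1 Setting

Let $\mathcal A$ be a countable alphabet and $F$ the shift on $Y^+=\mathcal A^{\mathbb N_0}$. Fix $\theta\in(0,1)$ and put $\operatorname{dist}(y,y')=\theta^{\min\{|i|:\,y_i\ne y_i'\}}$. Write $\|v\|=|v|_\infty+\operatorname{Lip}v$. Let $\mu$ be an $F$-invariant probability measure with transfer operator
$$Rv(y)=\sum_{a\in\mathcal A}g(ay)v(ay),$$
where $g>0$, $\sum_a g(ay)=1$ and $|\log g(ay)-\log g(ay')|\le C\operatorname{dist}(y,y')$. Thus $F$ is a full-branch Gibbs–Markov map. We use the same symbols $F,\mu,\operatorname{dist}$ on the natural extension $Y=\mathcal A^{\mathbb Z}$.

Let $\varphi:\mathcal A\to\mathbb N$ be any function whose values have greatest common divisor $1$. Let $f$ be the tower map over $(Y,F)$ with height $\varphi(y)=\varphi(y_0)$. It preserves an extension of $\mu$, which is infinite when $\varphi$ is not integrable. Functions on $Y$ are extended by zero. Put
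$$p_n=\mu(y\in Y:\varphi=n),\quad q_n=\sum_{j>n}p_j,\quad u_n=\mu(Y\cap f^{-n}Y),\quad U_n=\sum_{j=0}^n u_j .$$
Let $T_n=1_{Y^+}L^n1_{Y^+}$, where $L$ is the transfer operator of the one-sided tower.

This is the standard symbolic model of a nonuniformly expanding or hyperbolic map with a Young structure [Y] whose return time is a first return. Hölder observables on the base lift to Lipschitz functions, for suitable $\theta$, with the same correlations. The coding needs contraction only at returns, and no smoothness of the stable foliation.

Following Krickeberg [K], we call $f$ **mixing** if there are $\alpha_n>0$ such that
$$\alpha_n^{-1}\mu(B\cap f^{-n}B')\to\mu(B)\mu(B')$$
for all Borel sets $B,B'\subset Y$ with null boundary. Necessarily $\alpha_n\sim u_n$.

### 1.2 What was known

The existing general theorems assume $q_n\sim1/A(n)$ with $A$ regularly varying of index $\beta$. For $\beta\in(0,1)$ they give mixing with
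$$u_n\sim\frac{\sin\pi\beta}{\pi}\,\frac{A(n)}n. \tag{SRT}$$
Melbourne and Terhesiu [MT] proved this for $\beta>1/2$, extending Garsia–Lamperti [GL], and they also treated $\beta=1$. Gouëzel [G] proved it for $\beta\le1/2$ under the extra condition $p_n=O(q_n/n)$, extending Doney [D1]. Melbourne [M] transferred both results to invertible maps. For independent return times, Caravenna and Doney [CD] found the exact condition for (SRT).

Good mixing rates for invertible maps were obtained under rapid contraction of stable manifolds [M], or with anisotropic Banach spaces built for particular classes of maps [LT, BT]. The general case of slow contraction was left open in [M, §§7–8].

Much less is known without regular variation. An aperiodic recurrent Markov shift is mixing exactly when the chain has the strong ratio limit property, that is, when $u_{n+1}/u_n\to1$ [K, O]. The question of when this ratio converges goes back to de Bruijn and Erdős [BE]; see [GOR], and [vD] for a recent discussion.

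For intermittent interval maps, Thaler proved convergence of normalised *sums* of iterates of the transfer operator in general [T1]. Convergence of individual iterates was proved under regular variation [T2, MT, G]. Aaronson [A3] recently proved it for exact parabolic inner functions, by complex analysis.

### 1.3 Results

**Theorem A.** *The following are equivalent.*

*(a) $p_n=o(u_n)$.*

*(b) $u_{n+1}/u_n\to1$, and $T_nv/u_n\to\int v\,d\mu$ uniformly on $Y^+$ for every Lipschitz $v$.*

*(c) $f$ is mixing.*

*(d) $f$ is mixing of all orders: for all $r\ge1$ and all bounded, a.e. continuous $v_0,\dots,v_r$ on $Y$,*
$$\frac1{u_{n_1}\cdots u_{n_r}}\int v_0\cdot v_1\circ f^{n_1}\cdots v_r\circ f^{n_1+\dots+n_r}\,d\mu\to\prod_i\int v_i\,d\mu\qquad\text{as }\min_i n_i\to\infty.$$

The necessity of (a) is elementary. As far as I know, its sufficiency is new even for independent return times, where it reads as follows.

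**Corollary.** *An irreducible, aperiodic, recurrent Markov chain has the strong ratio limit property if and only if, for some (equivalently, every) state $x$,*
$$\mathbb P_x(\text{first return to $x$ at time }n)=o\big(\mathbb P_x(\text{at $x$ at time }n)\big).$$

Condition (a) can fail. Take independent letters $i\ge1$ with probabilities $2^{-i}$ and $\varphi(i)=n_i$, where $1=n_1<n_2<\cdots$. The words in the first $i-1$ letters have finite total probability. So we can choose $n_i$ so large that they contribute less than $2^{-i}$ to $u_{n_i}$, and then $p_{n_i}\ge u_{n_i}/2$. On average, however, mixing never fails.

**Theorem B.** *For every tower as in §1.1 and all measurable $B,B'\subset Y$,*
$$\sum_{n\le N}|u_{n+1}-u_n|=o(U_N),\qquad \sum_{n\le N}\big|\mu(B\cap f^{-n}B')-u_n\mu(B)\mu(B')\big|=o(U_N).$$

In the terminology of [A1], $(u_n)$ is *smooth* and $f$ is *rationally weakly mixing*. Aaronson [A1, A2] asked whether every aperiodic recurrent renewal sequence is smooth, even along a subsequence, and whether smoothness implies the strong ratio limit property. The answers are yes and, by the example above, no.

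To check (a) one needs only a lower bound for $u_n$. This leads to conditions on the law of $\varphi$ alone.

**Theorem C.** *In (ii) and (iii), let $A>0$ be regularly varying of index $\beta\in(0,1)$.*

*(i) If $p_n\le Cp_j$ for all $n\ge j\ge j_0$, then $f$ is mixing.*

*(ii) If $q_n\asymp1/A(n)$, then $u_n\gtrsim A(n)/n$ for large $n$. Hence $f$ is mixing if $p_n=o(A(n)/n)$, which is automatic when $\beta>1/2$.*

*(iii) If $q_n\sim1/A(n)$, then (SRT) holds if and only if*
$$\lim_{\delta\to0}\limsup_{n\to\infty}\frac n{A(n)}\sum_{1\le i\le\delta n}p_{n-i}\frac{A(i)^2}i=0. \tag{CD}$$
*In that case $f$ is mixing.*

Condition (CD) is that of [CD]. By (iii), it is the exact replacement for the smooth tails condition of [G, M] in our setting.

Mixing is strictly weaker than (SRT), even under regular variation. For $\beta<1/2$, take $p_n$ proportional to $n^{-1-\beta}+\sum_i i^{-\beta}n^{\beta-1}1_{\{4^i-i\le n<4^i\}}$. Then $q_n\sim cn^{-\beta}$ and (ii) gives mixing, but (CD) fails along $n=4^i$.

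**Theorem D.** *Let $f:[0,1]\to[0,1]$ have finitely many branches, at least two. Assume that each extends to an increasing $C^2$ diffeomorphism of a closed interval onto $[0,1]$, with a unique fixed point and with derivative greater than $1$ at all other points. Let $P$ be the transfer operator for Lebesgue measure. Then there are an invariant density $h>0$ and numbers $\alpha_n>0$, with $\alpha_{n+1}/\alpha_n\to1$, such that for every Riemann integrable $\rho$*
$$\alpha_n^{-1}P^n\rho\to h\int_0^1\rho\,dx$$
*uniformly on compact sets containing no neutral fixed point.*

Nothing further is assumed at the neutral fixed points. For example, $f(x)-x$ may be infinitely flat there, or may oscillate between different powers.

**Theorem E.** *Let $\beta\in(0,1)$ and $p_n=O(n^{-1-\beta})$. Suppose that*
$$\Big|T_nv-\alpha_n\int v\,d\mu\Big|_\infty\le e_n\|v\|$$
*for Lipschitz $v$ on $Y^+$. Here $\alpha_n=O(n^{\beta-1})$, $\alpha_{n+1}-\alpha_n=O(n^{\beta-2})$, and $e_n$ is regularly varying with index in $[-1,0)$. Then for Lipschitz $v,w$ on the two-sided space $Y$,*
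$$\Big|\int v\cdot w\circ f^n\,d\mu-\alpha_n\int v\,d\mu\int w\,d\mu\Big|\le C(e_n+n^{-1})\|v\|\|w\|.$$

So rates and higher order asymptotics pass to invertible systems in the situation left open in [M]. The logarithmic loss incurred in [M] under exponential contraction also disappears.

**Scope.** We use full branches and first returns throughout. Some of the cited results also allow induced maps without full branches, or without a Markov structure. We make no claim about those.

**Method.** Condition on a return at time $n$. The excursions from $Y$ before time $n$ are then exchangeable up to bounded distortion. Under (a), replacing one long excursion by an arbitrary sequence of excursions of the same total duration gains a large factor of probability. Counting records shows that this replacement has bounded multiplicity on average, so long excursions are rare (§3). A Liouville theorem converts this into mixing (§4).

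## 2. Words and bridges

Constants in $\lesssim$ and $\asymp$ depend only on the system unless stated otherwise. Terms of sequences with negative index are zero.

A word $\omega=\omega_1\cdots\omega_k$ has *length* $k$, *size* $\varphi(\omega)=\sum_i\varphi(\omega_i)$ and *weight* $m(\omega)=\mu[\omega]$. The empty word has weight $1$. Put $g_\omega(y)=\prod_i g(\omega_i\cdots\omega_ky)$, so that $m(\omega)=\int g_\omega\,d\mu$ and $g_{\omega\sigma}(y)=g_\omega(\sigma y)g_\sigma(y)$. Summing a geometric series gives $|\log g_\omega(y)-\log g_\omega(y')|\lesssim\operatorname{dist}(y,y')$. Hence
$$g_\omega\asymp m(\omega),\qquad m(\omega\sigma)\asymp m(\omega)m(\sigma). \tag{1}$$

We have $u_n=\sum_{\varphi(\omega)=n}m(\omega)$ and $T_nv(y)=\sum_{\varphi(\omega)=n}g_\omega(y)v(\omega y)$. Therefore
$$|T_nv|_\infty\lesssim u_n|v|_\infty,\qquad\|T_nv\|\lesssim u_n\|v\|. \tag{2}$$
Let $R_av(y)=g(ay)v(ay)$, so $\|R_a\|\lesssim m(a)$. Splitting off the last or the first letter gives, for $n\ge1$,
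$$T_nv(y)=\sum_a g(ay)\,T_{n-\varphi(a)}v(ay),\qquad T_nv=\sum_aT_{n-\varphi(a)}R_av. \tag{3}$$
We use the standard fact that $R$ has a spectral gap on Lipschitz functions, so that $R^iv\to\int v\,d\mu$ uniformly [AD].

The set $S=\{k\ge0:u_k>0\}$ is a semigroup containing all integers $k\ge k_0$, for some $k_0\ge1$. Moreover
$$u_{n+k}\gtrsim u_nu_k,\qquad U_n\to\infty,\qquad u_n^{1/n}\to1. \tag{4}$$
The first statement follows from (1). The second holds because the words of each length have total weight $1$. The third follows from the first two, $u_n\le 1$ and Fekete's lemma.

By (1), *cutting a word into a bounded number of pieces and permuting them changes its weight by a bounded factor*. We call this **rearrangement**.

Let $\varphi_k=\sum_{i<k}\varphi\circ F^i$ and $s_k(n)=\mu(\varphi_k=n)$, so that $u_n=\sum_ks_k(n)$. Rearrangement gives, for $k,n\ge1$,
$$n\,s_k(n)\asymp k\sum_j jp_j\,s_{k-1}(n-j),\qquad s_k(n)\lesssim k\sum_{j\ge n/k}p_j\,s_{k-1}(n-j). \tag{5}$$
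For the first relation, write $n=\sum_i\varphi(\omega_i)$ and, in the $i$th term, move the $i$th letter to the front. For the second, note that some letter has size at least $n/k$.

For $n\ge k_0$, the **bridge** is the probability $\mathbb P_n(\omega)=m(\omega)/u_n$ on words of size $n$. Let $K$ be the length of the word and $X_i$ the size of its $i$th letter, with $X_i=0$ for $i>K$. Put
$$\tau_n(J)=\mathbb P_n(X_1>J)\asymp u_n^{-1}\sum_{j>J}p_ju_{n-j}. \tag{6}$$
Call a set $\mathcal N$ of integers $n\ge k_0$ **tight** if $\sup_{n\in\mathcal N}\tau_n(J)\to0$ as $J\to\infty$. Since $\tau_n(J)=0$ for $J\ge n$, the supremum may be replaced by a limit superior.

The next lemma plays the role of de Finetti's theorem.

**Lemma 1.** *Let $W$ be a set of words of length $l\ge1$, and let $r\in\{2,3\}$. Then*
$$\mathbb P_n(\omega\text{ begins with a word of }W)^r\lesssim\mathbb P_n(\omega\text{ begins with $r$ consecutive words of }W)+l\,\mathbb E_n[1/K],$$
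*with a constant independent of $W$, $l$ and $n$.*

*Proof.* Cut $\omega$ into $N=\lfloor K/l\rfloor$ blocks of length $l$ and a remainder. Let $\xi_i$ be the indicator that the $i$th block exists and lies in $W$. Let $D=N^{-1}\sum_i\xi_i$, with $D=0$ if $N=0$.

For each value of $K$, swapping blocks $1$ and $i$ is a bijective rearrangement. Hence $\mathbb E_n\xi_1\lesssim\mathbb E_nD$.

Now expand $D^r$. Tuples with a repeated index contribute at most $3/N\le6l/K$. A tuple of distinct indices is moved to $(1,\dots,r)$ by at most $r$ swaps. Hence $\mathbb E_nD^r\lesssim\mathbb E_n[\xi_1\cdots\xi_r]+l\,\mathbb E_n[1/K]$. Jensen's inequality finishes the proof. ∎

## 3. The criterion implies tightness

**Proposition 2.** *If $p_n=o(u_n)$, then $\{n:n\ge k_0\}$ is tight.*

*Proof.* For $J\ge k_0$ let $\varepsilon(J)=\sup_{j>J}p_j/u_j$. By hypothesis $\varepsilon(J)\to0$.

*Step 1: the bridge has many letters.* Fix $k$. By (5), for large $n$,
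$$s_k(n)\lesssim k\,\varepsilon(n/k-1)\sum_ju_j\,s_{k-1}(n-j)\lesssim k\,\varepsilon(n/k-1)\,u_n .$$
The last inequality uses (1) and the fact that a word has at most one factorisation $\omega\sigma$ with $\sigma$ of length $k-1$. So $\mathbb P_n(K=k)\to0$ for each $k$, and hence $\mathbb E_n[1/K]\to0$.

*Step 2: three long letters are unlikely.* We claim that
$$Q:=\mathbb P_n(X_1,X_2,X_3>J)\lesssim\varepsilon(J). \tag{7}$$
By rearrangement, $Q\lesssim\mathbb P_n(J<X_1\le\min(X_2,X_3))$. Let $\Omega_j$ be the set of words of size $n-j$ whose first two letters exist and have size at least $j$. Using $p_j\le\varepsilon(J)u_j$ and (1),
$$u_nQ\lesssim\sum_{j>J}p_j\sum_{\sigma\in\Omega_j}m(\sigma)\lesssim\varepsilon(J)\sum_{j>J}\ \sum_{\varphi(\omega)=j}\ \sum_{\sigma\in\Omega_j}m(\omega\sigma).$$
A given word of size $n$ appears in the last sum at most once for each $i\ge1$ for which it lies in
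$$E_i=\{\min(X_{i+1},X_{i+2})\ge X_1+\dots+X_i\}.$$
Here $i$ is the length of $\omega$. Thus $Q\lesssim\varepsilon(J)\sum_{i\ge1}\mathbb P_n(E_i)$.

Let $i\ge2$. For each pair of positions in $\{1,\dots,i+2\}$, consider the event that $K\ge i+2$ and both letters at these positions have strictly larger size than each of the other $i$. These $\binom{i+2}2$ events are disjoint. Any one is mapped bijectively onto any other by at most two transpositions, so their probabilities are uniformly comparable. One of them contains $E_i$. Hence $\mathbb P_n(E_i)\lesssim i^{-2}$, which proves (7).

*Step 3.* Apply Lemma 1 with $l=1$, $r=3$ and $W=\{a:\varphi(a)>J\}$. By Steps 1 and 2, $\limsup_n\tau_n(J)^3\lesssim\varepsilon(J)$. ∎

## 4. Tightness implies convergence

We need a Liouville theorem. Its proof is a maximum principle in the style of Erdős–Feller–Pollard and Choquet–Deny.

**Lemma 3.** *Let $(H_k)_{k\in S}$ be real functions on $Y^+$ with $\sup_k\|H_k\|<\infty$ and*
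$$H_k(y)=\sum_ag(ay)H_{k+\varphi(a)}(ay). \tag{8}$$
*Then all the $H_k$ are equal to one constant.*

*Proof.* Let $(G_k)_{k\ge k_0}$ be any solution of (8) with $\sup_k\|G_k\|<\infty$, and let $s=\sup_{k,y}G_k(y)$. We claim that for all $y^*\in Y^+$, $\varepsilon>0$ and $M\ge1$ there is $k\ge k_0$ with
$$G_{k+t}(y^*)\ge s-\varepsilon\qquad\text{for }0\le t<M. \tag{9}$$

The family $s-G_k$ is nonnegative and solves (8). Iterating, for every word $\omega$,
$$s-G_{k'}(y)\ge g_\omega(y)\big(s-G_{k'+\varphi(\omega)}(\omega y)\big).$$
Let $\sigma$ be an initial word of $y^*$, so long that every $G_k$ varies by at most $\varepsilon/2$ on $[\sigma]$. For $0\le t<M$ choose a word $\omega^t$ that begins with $\sigma$ and has size $\varphi(\sigma)+k_0+t$. Choose $(k',y)$ with $s-G_{k'}(y)\le\frac\varepsilon2\min_t\inf g_{\omega^t}$. Then (9) holds with $k=k'+\varphi(\sigma)+k_0$.

Apply (9) to $G_k=\pm(H_{k+1}-H_k)$ and sum over $t$. This gives $M(s-\varepsilon)\le2\sup_k|H_k|_\infty$ for all $M$ and $\varepsilon$, so $s\le0$ for both signs. Thus $H_k=H$ is independent of $k\ge k_0$. Applying (9) to $G_k=H$ gives $H(y^*)=\sup H$ for every $y^*$. For the remaining $k\in S$, iterate (8) $k_0$ times. ∎

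**Proposition 4.** *Let $\mathcal N$ be infinite and tight, let $k\in S$, and let $v$ be Lipschitz on $Y^+$. Then $T_{n-k}v/u_n\to\int v\,d\mu$ uniformly as $n\to\infty$ in $\mathcal N$.*

*Proof.* All limits in $n$ are taken in $\mathcal N$.

*Step 1: a uniform ratio bound.* By (5) and (6), $\mathbb P_n(K=i)\lesssim i\,\tau_n(n/i-1)\to0$ for each $i$. So $\mathbb E_n[1/K]\to0$.

For $k\in S$ let $r_k=\limsup_n u_{n-k}/u_n$. By (4), $r_k\lesssim1/u_k$. Take a word $\sigma$ of size $k\ge1$. The bridge begins with $\sigma$ with probability $\asymp m(\sigma)u_{n-k}/u_n$, and with $\sigma\sigma$ with probability $\asymp m(\sigma)^2u_{n-2k}/u_n$. Lemma 1 with $W=\{\sigma\}$ therefore gives $r_k^2\le Cr_{2k}$, with $C\ge1$ independent of $k$. Iterating,
$$(r_k/C)^{2^i}\le r_{2^ik}/C\lesssim1/u_{2^ik}.$$
Since $u_n^{1/n}\to1$, we conclude that $r_k\le C$ for all $k\in S$.

*Step 2: subsequential limits are constant.* Let $\mathcal V$ be the countable set consisting of $1$, $R^iv$ and $R_aR^iv$, for $i\ge0$ and $a\in\mathcal A$. By (2), Step 1 and separability of $Y^+$, every subsequence has a further subsequence along which
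$$T_{n-k}\psi/u_n\to H_k^\psi\quad\text{pointwise, for all }\psi\in\mathcal V,\ k\in S.$$
Moreover $\sup_k\|H_k^\psi\|\lesssim\|\psi\|$.

Consider the first identity in (3) at time $n-k$, divided by $u_n$. By (2), (4) and (6), the letters with $\varphi(a)>J$ contribute $\lesssim|\psi|_\infty\tau_n(J)/u_k$. By tightness this is small for large $J$, uniformly in $n$. Each letter with $\varphi(a)\le J$ contributes at most $C_{k,J}|\psi|_\infty m(a)$, which is summable.

We may therefore pass to the limit, and $(H^\psi_k)$ solves (8). By Lemma 3, $H_k^\psi$ is a constant $\Lambda(\psi)$ independent of $k$. Since $\int T_n1\,d\mu=u_n$, we have $\Lambda(1)=1$.

*Step 3: identifying the constant.* Let $\psi=R^iv$. The same bounds apply to the second identity in (3) and give $\Lambda(\psi)=\sum_a\Lambda(R_a\psi)$. This sum equals $\Lambda(R\psi)$ by dominated convergence. So $\Lambda(v)=\Lambda(R^iv)$ for all $i$. By (2) and $\Lambda(1)=1$,
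$$\Big|\Lambda(R^iv)-\int v\,d\mu\Big|\lesssim\Big|R^iv-\int v\,d\mu\Big|_\infty\to0 .$$
Hence $T_{n-k}v/u_n\to\int v\,d\mu$ pointwise along all of $\mathcal N$, for every $k\in S$ and every Lipschitz $v$.

*Step 4: uniformity.* Given $\varepsilon>0$, choose $l$ with $\theta^l<\varepsilon$ and a finite set $W$ of words of length $l$ with total weight $m(W)>1-\varepsilon$. Let $\zeta_n$ be the total weight of the words of size $n-k$ that do not end with a word of $W$. Then
$$\zeta_n=u_{n-k}-\sum_{\sigma\in W}\int g_\sigma(y)\,T_{n-k-\varphi(\sigma)}1(\sigma y)\,d\mu(y),$$
so $\zeta_n/u_n\to1-m(W)<\varepsilon$ by Step 3. Also
$$T_{n-k}v(y)=\sum_{\sigma\in W}g_\sigma(y)\,T_{n-k-\varphi(\sigma)}v(\sigma y)+O(\zeta_n|v|_\infty).$$
Fix $y^*\in Y^+$. For large $n$, replacing $\sigma y$ by $\sigma y^*$ in the sum costs $O(\varepsilon u_n\|v\|)$, by (2) and Step 1. By (1), $\sum_{\sigma\in W}g_\sigma(y)=1-O(\varepsilon)$ uniformly in $y$. Convergence at the finitely many points $\sigma y^*$ now gives
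$$\limsup_n\Big|T_{n-k}v/u_n-\int v\,d\mu\Big|_\infty\lesssim\varepsilon\|v\|.\qquad∎$$

## 5. Proofs of Theorems A and B

A two-sided cylinder in $Y$ with past word $\sigma$ and future word $\sigma'$ equals $f^{\varphi(\sigma)}[\sigma\sigma']$. So correlations of two-sided cylinders are correlations of one-sided cylinders, at times shifted by constants.

*Proof of Theorem A.* (a)⇒(b). Apply Propositions 2 and 4. The case $k=0$ gives uniform convergence. The cases $v=1$ and $k=k_0,k_0+1$ give $u_{n+1}/u_n\to1$.

(b)⇒(d). If $v_i=1_{B_i}$ with $B_i$ one-sided cylinders, the integral in (d) equals
$$\int1_{B_r}T_{n_r}\big(\cdots1_{B_1}T_{n_1}1_{B_0}\big)\,d\mu .$$
The limit follows from (b) and (2) by induction on $r$. Since $u_{n+1}\sim u_n$, it also holds for two-sided cylinders.

The left side of (d) integrates $v_0\otimes\dots\otimes v_r$ against a finite measure on $Y^{r+1}$. We have shown that these measures converge to $\mu^{\otimes(r+1)}$ on products of cylinders, including the whole space. Every open set is a countable disjoint union of such products. The portmanteau theorem gives weak convergence, and hence (d).

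(d)⇒(c) is immediate.

(c)⇒(a). The set $B=\{\varphi>J\}$ has empty boundary. For $n>J$ we have $p_n\le\mu(B\cap f^{-n}Y)$, so $\limsup_n p_n/u_n\le q_J$. Let $J\to\infty$. ∎

*Proof of the Corollary.* By Orey's theorem [O], the strong ratio limit property is equivalent to $u_{n+1}/u_n\to1$ for the return probabilities $u_n$ of any one state. Let $p_n$ be the first return probabilities. Theorem A, with $\mathcal A=\{a:p_a>0\}$, $g(ay)=p_a$ and $\varphi(a)=a$, gives sufficiency. Necessity follows from $u_n\ge p_n+\sum_{j\le J}p_ju_{n-j}$ for $n>J$. ∎

*Proof of Theorem B.* By (6), $\sum_{n\le N}u_n\tau_n(J)\lesssim q_JU_N$. Choose $J_i$ with $q_{J_i}\le4^{-i}$, and put
$$\mathcal N_M=\Big\{n\ge k_0:\sum_{i\ge1}2^i\tau_n(J_i)\le M\Big\}.$$
This set is tight. By Markov's inequality, $\sum_{k_0\le n\le N,\ n\notin\mathcal N_M}u_n\lesssim U_N/M$.

Fix $k\in S$ and a Lipschitz $v$. The sequence $|T_{n-k}v/u_n-\int v\,d\mu|_\infty$ is bounded, by (2) and (4). It tends to $0$ along each $\mathcal N_M$, by Proposition 4. Letting $M\to\infty$,
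$$\sum_{n\le N}\Big|T_{n-k}v-u_n\int v\,d\mu\Big|_\infty=o(U_N).$$
Taking $v=1$ and $k=k_0,k_0+1$ proves the first assertion. Taking $k=0$ proves the second for one-sided cylinders. By the first assertion it extends to two-sided cylinders, and hence to their finite disjoint unions.

Such unions are dense in the measure algebra of $Y$. By (1), $\mu(Y\cap f^{-i}Y\cap f^{-i-j}Y)\lesssim u_iu_j$. So both functions $\sum_{n\le N}1_Y\circ f^{\pm n}$ have $L^2(Y)$ norm $\lesssim U_N$. By Cauchy–Schwarz, changing $B$ or $B'$ by a set of measure $\varepsilon$ changes the second sum in the theorem by $O(\varepsilon^{1/2}U_N)$. ∎

## 6. Proof of Theorem C

### Part (i)

For fixed $I$ and large $n$, we have $u_n\gtrsim\sum_{i\le I}u_ip_{n-i}\gtrsim U_Ip_n$. Since $U_I\to\infty$, condition (a) holds.

### Local estimates

Assume now that $q_n\asymp1/A(n)$. We may take $A$ continuous and strictly increasing on $[0,\infty)$, with $A(0)=1/2$ and $A(1)=1$. Let $a_k=A^{-1}(k)$. We use Karamata's theorem and Potter's bounds [BGT]. In particular,
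$$\int_Y\min(\varphi/x,1)\,d\mu\lesssim1/A(x)\qquad(x\ge1). \tag{10}$$

Let $d$ be the greatest common divisor of the differences of values of $\varphi$. Then $\varphi\equiv\kappa\pmod d$ for some $\kappa$ coprime to $d$.

Put $R(t)=\sum_ae^{it\varphi(a)}R_a$. This family is norm continuous, and $\|R(t)-R\|\lesssim1/A(1/|t|)$ for small $t$, by (10). By [AD], $R(t)$ has spectral radius less than $1$ unless $e^{it\varphi}=z\,\chi\circ F/\chi$ for a constant $z$ and a Lipschitz function $\chi$ of modulus one. Evaluating at the fixed points of $F$ shows that this exception forces $t\in(2\pi/d)\mathbb Z$.

For small $t$, perturbation of the simple eigenvalue $1$ gives a leading eigenvalue
$$\lambda(t)=\int_Y e^{it\varphi}d\mu+O\big(A(1/|t|)^{-2}\big). \tag{11}$$
For a sufficiently small fixed $\delta$ and all small $t$,
$$\int_Y(1-\cos t\varphi)\,d\mu\gtrsim\mu(\delta/|t|<\varphi\le1/|t|)\gtrsim1/A(1/|t|).$$
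Since $\int_Y e^{it\varphi_k}d\mu=\int R(t)^k1\,d\mu$, these facts yield
$$\Big|\int_Y e^{it\varphi_k}d\mu\Big|\lesssim e^{-ck/A(1/|t|)}\qquad(0<|t|\le\pi/d). \tag{12}$$
For $1/a_k\le|t|\le\pi/d$, Potter's bounds give $k/A(1/|t|)\gtrsim(a_k|t|)^{\beta/2}$. Fourier inversion on the lattice $k\kappa+d\mathbb Z$ then gives
$$s_k(n)\lesssim a_k^{-1},\qquad|s_k(n+d)-s_k(n)|\lesssim a_k^{-2}. \tag{13}$$

### Part (ii)

By (10), $\mu(\varphi_k>Ma_k)\lesssim k/A(Ma_k)$. For a large fixed $M$ this probability is at most $1/2$. So $s_k(x_k)\gtrsim1/a_k$ for some $x_k\le Ma_k$. By (13) there is $c>0$ such that, with $\ell_k=\lfloor ca_k\rfloor$,
$$s_k(x_k+di)\gtrsim1/a_k\qquad(0\le i\le\ell_k).$$

Fix $r$ and let $k$ be large. Every integer in $[r\ell_k/3,2r\ell_k/3]$ is a sum of $r$ integers from $[0,\ell_k]$ in $\gtrsim_r\ell_k^{r-1}$ ways. Concatenating $r$ words and using (1), we get $s_{rk}(n)\gtrsim_r1/a_k$ whenever
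$$n\equiv rk\kappa\pmod d,\qquad\frac n{x_k+2d\ell_k/3}\le r\le\frac n{x_k+d\ell_k/3}. \tag{14}$$
The endpoints and the length of this interval for $r$ are all $\asymp n/a_k$.

Fix $M'$ large, and consider those $k\equiv1\pmod d$ with $M'a_k\le n\le2M'a_k$. For large $n$ there are $\asymp A(n)$ of them. For each, the interval in (14) has length at least $d$, so (14) has a solution $r(k)$, bounded independently of $k$ and $n$. The map $k\mapsto r(k)k$ has bounded multiplicity. Hence $u_n\gtrsim A(n)/n$.

The mixing statement follows from Theorem A. If $\beta>1/2$, then $p_n\le q_{n-1}=o(A(n)/n)$.

### Part (iii)

Write $b_r(n)=A(n)^r/\max(n,1)$.

*Reduction to short words.* This reduction is classical [GL, D1, G]. Let $Z$ be the positive stable variable with $\mathbb Ee^{-xZ}=e^{-\Gamma(1-\beta)x^\beta}$, and let $\gamma$ be its density. By (11) and the stable limit theorem for independent variables, $\lambda(t/a_k)^k\to\mathbb Ee^{itZ}$. With (12), Fourier inversion gives
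$$a_ks_k(n)-d\,\gamma(n/a_k)\to0\quad\text{as }k\to\infty,\text{ uniformly in }n\equiv k\kappa\pmod d.$$
For given $n$, the admissible $k$ form one residue class modulo $d$. So for $0<\eta<\eta'$, Riemann sums give
$$\frac1{b_1(n)}\sum_{\eta A(n)<k\le\eta'A(n)}s_k(n)\to\int_\eta^{\eta'}x^{-1/\beta}\gamma(x^{-1/\beta})\,dx>0. \tag{15}$$
The integral over $(0,\infty)$ equals $\beta\,\mathbb EZ^{-\beta}=\pi^{-1}\sin\pi\beta$.

By (1), the first $\lfloor k/2\rfloor$ letters all have size at most $n$ with probability at most $(1-cq_n)^{\lfloor k/2\rfloor}$. Applying (13) to the remaining letters gives
$$s_k(n)\lesssim a_k^{-1}e^{-c'k/A(n)}. \tag{16}$$
By (15) and (16), (SRT) is equivalent to
$$\lim_{\eta\to0}\limsup_{n\to\infty}\frac1{b_1(n)}\sum_{k\le\eta A(n)}s_k(n)=0. \tag{17}$$
If (17) holds, then $p_n=s_1(n)=o(b_1(n))=o(u_n)$, so $f$ is mixing. It remains to show that (17) is equivalent to (CD).

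Put $\pi_n(i)=\frac{n-i}np_{n-i}$ for $0\le i<n$. By (5) and (10),
$$s_k(n)\asymp k\sum_i\pi_n(i)s_{k-1}(i),\qquad\sum_i\pi_n(i)\lesssim1/A(n). \tag{18}$$

*(CD) implies (17).* The term $i=1$ in (CD) gives $p_n=o(b_1(n))$. So (CD) remains true for
$$I(\delta,n)=\sum_{0\le i\le\delta n}p_{n-i}b_2(i).$$
For $\delta n<i<n$ we have $b_r(i)\le b_r(n)/\delta$. Using one fixed small $\delta$, we get $\sum_i\pi_n(i)b_2(i)\lesssim b_1(n)$.

We use weighted renewal sums (compare [D2]):
$$W_r(n)=\sum_{k\ge0}(k+1)^rs_k(n).$$
We claim that $W_r\lesssim_r b_{r+1}$ for all integers $r\ge0$. For $r>1/\beta$ this follows from (16) and Karamata's theorem. If it holds for $r+1$, then (18) gives, for $n\ge1$,
$$W_r(n)\lesssim_r\sum_i\pi_n(i)W_{r+1}(i)\lesssim_r A(n)^r\sum_i\pi_n(i)b_2(i)\lesssim b_{r+1}(n).$$
The claim follows by downward induction. Using (18) once more,
$$\sum_{k\le\eta A(n)}s_k(n)\lesssim\sum_{i\le\delta n}\pi_n(i)W_1(i)+\eta A(n)\sum_{i>\delta n}\pi_n(i)W_0(i)\lesssim I(\delta,n)+\frac\eta\delta\,b_1(n).$$
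Divide by $b_1(n)$. Let $n\to\infty$, then $\eta\to0$, then $\delta\to0$.

*(17) implies (CD).* By (15) there is $i_0$ such that $\sum_{k\le2A(i)}(k+1)s_k(i)\gtrsim b_2(i)$ for $i\ge i_0$. So for $\delta\le1/2$, (18) gives
$$\sum_{i_0\le i\le\delta n}p_{n-i}b_2(i)\lesssim\sum_{k\le2A(\delta n)+1}s_k(n).$$
For large $n$ we have $2A(\delta n)+1\le3\delta^\beta A(n)$, so (17) controls the right side. The terms with $i<i_0$ are $o(b_1(n))$ because $p_n=o(b_1(n))$. ∎

## 7. Proof of Theorem D

In this section letters label the branches of $f$. Let $\psi_a$ be the inverse branches and $x_a$ their fixed points. For a word $z=z_1\cdots z_n$ put $\psi_z=\psi_{z_1}\circ\dots\circ\psi_{z_n}$ and $I_z=\psi_z[0,1]$. We have $0<\psi_a'\le1$, and $x_a\notin I_b$ for $b\ne a$.

Call $c$ a *base word* if $c=a^tb$ with $t\ge1$ and $a\ne b$, or if $c=a$ with $x_a$ not neutral. Then $\psi_c$ is a strict contraction, and two distinct occurrences of $c$ in a word cannot overlap. Since $I_{a^t}$ shrinks to $x_a$, every compact set without neutral fixed points is covered by finitely many $I_c$.

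Fix a base word $c$; constants may depend on it. Let $Z_n$ be the set of words of length $n$ not containing $c$, and let $Z=\bigcup_{n\ge0}Z_n$. For $z\in Z$, the only occurrence of $c$ in $zc$ is the final one. So the intervals $I_{zc}$ have disjoint interiors, and
$$\sum_{z\in Z}|I_{zc}|\le1. \tag{19}$$

*Step 1: inducing on $I_c$.* For $z\in Z$ and $x,x'\in I_c$,
$$|\log\psi_z'(x)-\log\psi_z'(x')|\lesssim\sum_{\tilde z\text{ a suffix of }z}|\psi_{\tilde z}x-\psi_{\tilde z}x'|.$$
By (19) the right side is at most $1$. This bounded distortion gives $|\psi_{\tilde z}x-\psi_{\tilde z}x'|\lesssim|I_{\tilde zc}||x-x'|$, so the right side is in fact $\lesssim|x-x'|$.

The inverse branches of the first return map to $I_c$ are the maps $\psi_{cz}|_{I_c}$, $z\in Z$. They contract uniformly and have uniformly Lipschitz log-derivatives. Every word has the form $z^0(cz^1)\cdots(cz^r)$ with $z^i\in Z$. Hence all maps $\psi_z$ have uniformly bounded distortion on $I_c$. Applying this to the finitely many base words $ba$ gives
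$$\sup_{I_{ba}}\psi_z'\lesssim|I_{zbac}|\qquad\text{for all words $z$ and all letters }b\ne a. \tag{20}$$

All but countably many points have infinitely many changes of letter in their itinerary, and so lie in arbitrarily short intervals $I_{zba}$. By (20), a fixed proportion of each such interval eventually enters $I_c$. By the Lebesgue density theorem, almost every point enters $I_c$.

So the first return map is a full-branch Gibbs–Markov map, with a Lipschitz invariant density bounded away from zero. It follows in the standard way that $f$ is conservative and ergodic. It has a $\sigma$-finite invariant measure $h\,dx$, unique up to scaling, which we fix independently of $c$. The return times $|c|$ and $|c|+1$ both occur, where $|c|$ is the length of $c$. After normalising the measure on $I_c$, we are in the setting of §1.1.

*Step 2: the criterion.* Let $\lambda_n=\sum_{z\in Z_n}|I_{zc}|$, so that $p_{n+|c|}\asymp\lambda_n$. Splitting off the first $i$ letters gives
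$$\lambda_n\le\lambda_{n-i}\sum_{z\in Z_i}\sup_{[0,1]}\psi_z' .$$
The constant words $a^i$ contribute at most $1$ each to this sum. Any other $z\in Z_i$ is uniquely of the form $\tilde zba^t$ with $b\ne a$ and $t\ge1$. By (20),
$$\sup_{[0,1]}\psi_z'\le\sup_{I_{ba}}\psi_{\tilde z}'\lesssim|I_{\tilde zbac}|.$$
The word $\tilde zba$ lies in $Z$ and, given $i$, determines $z$. So by (19) the sum is bounded uniformly in $i$. Thus $\lambda_n\lesssim\lambda_{n-i}$, and Theorem C(i) applies.

Let $\rho$ be Lipschitz on $[0,1]$. Then $\rho=P^{|c|}\tilde\rho$ a.e., where $\tilde\rho=(\rho/\psi_c')\circ\psi_c^{-1}$ on $I_c$ and $\tilde\rho=0$ elsewhere. On $I_c$ we have $P^n\tilde\rho=h\,T_n(\tilde\rho/h)$ a.e. Put $\alpha_n^c=u_n/\int_{I_c}h\,dx$. By Theorem A(b) and the continuity of $P^n\rho$, we have $\alpha^c_{n+1}\sim\alpha_n^c$ and
$$P^n\rho/\alpha_n^c\to h\int_0^1\rho\,dx\quad\text{uniformly on }I_c. \tag{21}$$

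*Step 3: the normalisations agree.* Let $c'$ be another base word. Put $B_j=I_c\cap\{\varphi\ge j\}\cap f^{-j}I_{c'}$, where $\varphi$ is the return time to $I_c$. Kac's formula says that $\sum_{j\ge1}\int_{B_j}h\,dx=\int_{I_{c'}}h\,dx$. Decomposing according to the last visit to $I_c$ before time $n$ gives, for $n\ge J$,
$$\int_{I_{c'}}P^n1\,dx\ge\sum_{j=1}^J\int_{B_j}P^{n-j}1\,dx .$$
Apply (21) for $c$ and for $c'$, and then let $J\to\infty$. This gives $\liminf_n\alpha_n^{c'}/\alpha_n^c\ge1$. By symmetry, $\alpha_n^{c'}\sim\alpha_n^c$.

This proves the theorem for Lipschitz $\rho$. A Riemann integrable $\rho$ lies between two Lipschitz functions with arbitrarily close integrals, and $P$ is positive. ∎

## 8. Proof of Theorem E

The argument of [M] approximates $w$ over a fixed number of iterates of $f$. We instead decompose $w$ according to the number of *returns*. Assume $\|v\|=\|w\|=1$.

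Given the future $y\in Y^+$, the past ends with the word $\sigma$ with conditional probability $g_\sigma(y)$. So the conditional laws of the past given $y$ and given $y'$ agree up to a factor $e^{C\operatorname{dist}(y,y')}$. Hence $\bar v=\mathbb E[v\mid\text{future}]$ satisfies $\|\bar v\|\lesssim1$.

Let $w^{(k)}$ be $w$ evaluated after replacing all coordinates of index less than $-k$ by a fixed letter. Put $w_0=w^{(0)}$ and $w_k=w^{(k)}-w^{(k-1)}$ for $k\ge1$. Then $w=\sum_kw_k$ and $|w_k|_\infty\lesssim\theta^k$. Also $w_k\circ F^k$ depends only on the future.

Split according to whether the return at time $n\ge1$ is at least the $k$th return. This gives
$$\int v\cdot w_k\circ f^n\,d\mu=\sum_{j=0}^n\int_{\{\varphi_k=j\}}T_{n-j}\bar v\cdot w_k\circ F^k\,d\mu+O\Big(\theta^k\sum_{i<k}s_i(n)\Big). \tag{22}$$
By (5), $s_k(j)\lesssim k^{2+\beta}j^{-1-\beta}$ for $j\ge1$. Hence $\sum_k\theta^ks_k(j)\lesssim(1+j)^{-1-\beta}$. The numbers
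$$c_j=\sum_k\int_{\{\varphi_k=j\}}w_k\circ F^k\,d\mu$$
therefore satisfy $|c_j|\lesssim(1+j)^{-1-\beta}$ and $\sum_jc_j=\int w\,d\mu$. Summing (22) over $k$ and using the hypothesis on $T_n$,
$$\int v\cdot w\circ f^n\,d\mu=\int v\,d\mu\sum_{j=0}^nc_j\alpha_{n-j}+O\Big(\sum_{j=0}^n(1+j)^{-1-\beta}e_{n-j}+n^{-1-\beta}\Big).$$
Splitting at $j=n/2$ shows that the error term is $O(e_n)$. Finally,
$$\sum_{j=0}^nc_j\alpha_{n-j}-\alpha_n\int w\,d\mu=\sum_{j\le n/2}c_j(\alpha_{n-j}-\alpha_n)+\sum_{n/2<j\le n}c_j\alpha_{n-j}-\alpha_n\sum_{j>n/2}c_j .$$
The three terms are $O(n^{\beta-2}n^{1-\beta})$, $O(n^{-1-\beta}n^\beta)$ and $O(n^{\beta-1}n^{-\beta})$. Each is $O(1/n)$. ∎
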